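\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\SL}{SL}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title[Sublinear residual finiteness growth]{Sublinear residual finiteness growth of virtually special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Every finitely generated virtually special group has residual finiteness growth at most $n^{1-\epsilon}$, for some $\epsilon>0$ depending on the group. The best previous bounds were linear, even for free groups. For free groups we obtain $n^{4/5}(\log n)^3$. Hence a two-variable law for the symmetric group of degree $m$ has length at least $m^{5/4-o(1)}$.
\end{abstract}
\subjclass[2020]{Primary: 20E26; Secondary: 20F65, 20F36, 20B30}
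\keywords{Residual finiteness growth, right-angled Artin group, group law}
\maketitle
\tableofcontents

\section{Introduction}

This paper shows that the linear bound on the residual finiteness growth of right-angled Artin groups, and so of virtually special groups, can be lowered by a power of $n$. Our notation follows \cite{BHP}. Suppose that $A$ is residually finite and $X$ is a finite generating set. For $g\neq1$, the \emph{divisibility} $D_A(g)$ is the least index of a subgroup omitting $g$. Equivalently, it is the least size of an $A$-set on which $g$ acts nontrivially. The \emph{residual finiteness growth} of $A$ is the growth of
\[
\F_{A,X}(n)=\max\{D_A(g):0<\|g\|_X\le n\}.
\]

Our main result is proved in \S\ref{sec:raag}.

\begin{thm}\label{thm:raag}
For each finite simplicial graph $\Gamma$ there is $\epsilon>0$ such that the right-angled Artin group $A_\Gamma$ satisfies $\F_{A_\Gamma,X}(n)=O(n^{1-\epsilon})$. A bound of this form therefore holds for every finitely generated virtually special group.
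\end{thm}

\noindent
Bou-Rabee, Hagen and Patel \cite{BHP} proved the bound $n+1$ for the standard generators, by extending Stallings' argument for free groups \cite{Sta}. Theorem~\ref{thm:raag} applies to all the groups listed there, including Coxeter groups and hyperbolic $3$-manifold groups.

The exponent in Theorem~\ref{thm:raag} is very close to $1$. Our second result gives an explicit one for free groups.

\begin{thm}\label{thm:free}
If $A$ is a finitely generated free group, then $\F_{A,X}(n)=O\big(n^{4/5}(\log n)^3\big)$.
\end{thm}

\noindent
A nontrivial $w\in F_2$ is a law for $\mathrm{Sym}(m)$ exactly when $D_{F_2}(w)>m$, so we obtain the following.

\begin{cor}
There is $c>0$ such that, for $m\ge2$, every two-variable law for $\mathrm{Sym}(m)$ has length at least $c\,m^{5/4}(\log m)^{-15/4}$.
\end{cor}

\noindent
For $F_2$, Buskin \cite{Bus} obtained $n/2+2$. The best previous bound was $2n/5+O(1)$, due to Beker, Mili\'cevi\'c and Mrazovi\'c \cite{BMM}, who record the superlinearity of the shortest law as an open problem.

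Earlier constructions give each part of the word its own vertices. We instead let many long subwords run through one shared action, which they enter and leave through a few marked edges. Subwords that leave through the same edge must be told apart, so that each can be joined to its successor. We arrange that they are followed by different letters. This fails only where the word is periodic, and periodic stretches can be wrapped around short cycles. Gluing small actions together and wrapping powers of a generator are used in \cite{BMM}, following \cite{Bus}. The division into periodic and aperiodic stretches is familiar from the separating words problem \cite{Rob89}.

We do not determine the true growth. The laws of Kozma and Thom \cite{KT} give the lower bound $\exp(c(\log n/\log\log n)^{1/4})$ for $F_2$. For elements $uv^{-1}$ with $u,v$ positive words, Robson \cite{Rob96} proved the upper bound $O(\sqrt n)$. We do not reach his exponent for general words, nor do we obtain an $\epsilon$ independent of $\Gamma$.

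Section~\ref{sec:back} collects background and three tools for building actions. Theorem~\ref{thm:raag} is proved in \S\ref{sec:raag} and Theorem~\ref{thm:free} in \S\ref{sec:free}. The second proof is simpler and can be read first.

\section{Background}\label{sec:back}

\subsection{Quantifying residual finiteness}
Write $f\preceq g$ if $f(n)\le Cg(Cn)$ for some $C$. Let $H\le A$ be finitely generated groups. By \cite[Lemmas 2.1 and 2.2]{BHP}, we have $\F_H\preceq\F_A$ for any finite generating sets, and also $\F_A\preceq\F_H$ if the index is finite. A finitely generated virtually special group has a finite-index subgroup that embeds in some $A_\Gamma$ with $\Gamma$ finite \cite{HW}. So the second assertion of Theorem~\ref{thm:raag} follows from the first, and Theorem~\ref{thm:free} reduces to rank two.

We will use the theorem of Fine and Wilf \cite{FW}: two bi-infinite sequences of periods $p$ and $q$ that agree in $p+q$ consecutive places are equal.

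\subsection{Right-angled Artin groups}

\subsubsection{Notation}
Let $\Gamma$ have vertex set $V$, with $d=|V|$. The group $A=A_\Gamma$ is generated by $V$, and adjacent vertices commute. For $S\subseteq V$, let $A_S=\langle S\rangle$, let $\rho_S:A\to A_S$ be the retraction, and let $S^\perp$ be the set of vertices adjacent to all of $S$. Put $L_x=A_{x^\perp}$. Two vertices are \emph{dependent} if they are equal or nonadjacent. A subset of $V$ is \emph{connected} if it is connected under dependence.

The group $A$ embeds in some $\SL_k(\mathbb Z)$ \cite{DJ}. It is bi-orderable \cite{DT}, so it has unique roots. Hence $\lambda^2\in A_S$ implies $\lambda=\rho_S(\lambda)\in A_S$.

\subsubsection{Walls and intervals}
Groups act on sets on the right. An \emph{$x$-edge} of an $A$-set $\Omega$ is a pair $(\omega,\omega x)$. A \emph{wall} with label $x$ is an $L_x$-orbit of $x$-edges. Two walls \emph{cross} if they share a vertex and have adjacent labels. A wall is \emph{thin} if it is a single edge that is not a loop. Thin walls never cross one another. The walls of $A$ itself are the \emph{hyperplanes} of the universal cover of the Salvetti complex, on which $A$ also acts from the left. A \emph{chart} is a map $A\to\Omega$ commuting with the right action. It takes hyperplanes onto walls.

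We use standard facts about this cube complex and its geodesics; see \cite{Wis,DR}. The hyperplanes crossed by a geodesic, also called its \emph{letters}, are partially ordered: $p<q$ if they are disjoint and $p$ comes first. This labelled order is the \emph{heap} of the geodesic. It is generated by the pairs with dependent labels, and its down-sets are the prefixes of rearrangements of the word. For disjoint hyperplanes $p,q$, the \emph{interval} $[p,q]$ consists of $p$, $q$ and the \emph{interior} hyperplanes, which separate them. A \emph{path through} $[p,q]$ is a geodesic crossing exactly these hyperplanes. A chain is \emph{saturated} if no hyperplane separates consecutive members, and then consecutive labels are dependent.

\begin{enumerate}
\item[(I)] If $\Lambda$ is the set of labels in $[p,q]$, all paths through $[p,q]$ spell the same element, and their initial vertices form a coset of $A_{\Lambda^\perp}$.
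\item[(II)] If $p_0<\dots<p_k$, there is a path through $[p_0,p_k]$ that runs through the intervals $[p_{i-1},p_i]$ in turn, and moves along $p_i$ after crossing it.
\end{enumerate}

\subsubsection{Canonical completion and switching}
A directed graph labelled by $V$ is \emph{folded} if each vertex has at most one incoming and one outgoing edge with each label. The next lemma is the canonical completion of Haglund and Wise \cite{HW}; see \cite[\S2.2.4]{BHP}.

\begin{lem}\label{lem:comp}
Let $Y$ be a finite folded graph in which any two edges at a vertex with adjacent labels span a commutator square. Close each maximal $x$-path into a cycle, and let $x$ fix the vertices with no $x$-edge. This makes the vertex set an $A$-set. A wall containing an edge of $Y$ consists of edges of $Y$ connected by squares of $Y$.
\end{lem}

\begin{lem}\label{lem:switch}
Let $\Omega$ be an $A$-set with a set of pairwise noncrossing walls, called \emph{ports}. Match some of the ports in pairs, each pair having a common label $x$ and a chosen $L_x$-equivariant bijection. Exchanging the terminal vertices of corresponding edges gives an $A$-set $\Omega'$, in which unmatched thin ports remain thin.

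Let $p_0<\dots<p_k$, and let $\phi_i$ be a chart taking the ends of $[p_{i-1},p_i]$, but no interior hyperplane, to ports. Suppose that, for $0<i<k$, the restrictions of $\phi_i$ and $\phi_{i+1}$ to $p_i$ differ by one of the chosen bijections. Then some chart to $\Omega'$ agrees with $\phi_i$ on the part of the path \textup{(II)} between $p_{i-1}$ and $p_i$, for every $i$.
\end{lem}

\begin{proof}
We have replaced $x$ by $\theta_xx$, where $\theta_x$ permutes the initial vertices of the $x$-ports and commutes with $L_x$. If $x,y$ are adjacent, then $\theta_x$ and $\theta_y$ have disjoint supports, so $\theta_xx$ and $\theta_yy$ commute. An edge running along a port lies in a wall crossing that port, so it is unchanged. Thus thin ports remain thin, and the path (II) meets altered edges only at the $p_i$, where it passes from $\phi_i$ to $\phi_{i+1}$.
\end{proof}

\subsubsection{Small quotients}
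A quotient $Q$ of $A$ is \emph{faithful} on a path if distinct hyperplanes crossed by the path have distinct walls in $Q$, and disjoint ones have noncrossing walls. We reduce modulo a small prime, as in \cite{BR}, and use retractions to treat double cosets, as in \cite{Min}.

\begin{lem}\label{lem:quot}
For each $r\ge2$ there is a random quotient $Q$ of order $r^{O(1)}$ that is faithful on any given path of length at most $r$ with probability $1-O(r^{-2})$.
\end{lem}

\begin{proof}
Choose $p$ uniformly among the first $r^5$ primes, and let $\psi:A\to\SL_k(\mathbb F_p)$ be the reduction of an integral embedding. Let $Q$ be the image of $(\psi\rho_S)_{S\subseteq V}$. All the retractions descend to $Q$. In both $A$ and $Q$, an element $h$ lies in the image of $A_SA_T$ if and only if
\[
h=\rho_S(h)\rho_{S\cap T}(h)^{-1}\rho_T(h).
\]
If $\|h\|\le r$ and this equation fails in $A$, then it holds modulo only $O(r)$ primes, since the matrix entries are $e^{O(r)}$. Walls with equal or adjacent labels $x,y$, through edges starting at $h_1,h_2$, coincide or cross exactly when $h_1^{-1}h_2$ lies in the image of $L_xL_y$. Now sum over the at most $r^2$ pairs of edges.
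\end{proof}

\section{Virtually special groups}\label{sec:raag}

Fix $g\ne1$ of length at most $n$, with $n$ large. Add an isolated vertex $\tau$ to $\Gamma$, and keep the notation $A,V,d$ for the larger group. The heap of $\tau g\tau^{-1}$ is an interval. Choose a longest chain $s_0<\dots<s_m$ in it, called the \emph{spine}. By maximality, we have:
\begin{enumerate}
\item[(III)] A chain from $s_a$ to $s_b$ has at most $b-a$ steps. In particular $[s_a,s_b]$ has at most $d(b-a+1)$ letters.
\end{enumerate}
We will choose a large constant $K$ and then a small $\epsilon>0$. Put
\[
\kappa=\lceil n^\epsilon\rceil,\qquad u=\kappa^3,\qquad \pi=3d^2u,\qquad N=5\pi^2,\qquad R=\pi^K.
\]
Implied constants depend only on $\Gamma$. In particular, exponents written $O(1)$ do not depend on $K$.

\subsection{Bridges}
A \emph{bridge} for a family of intervals is a finite $A$-set with a chart for each interval, subject to two conditions. The ends of the intervals go to distinct thin walls, its ports. No interior hyperplane of any of the intervals goes to a port. By Lemma~\ref{lem:switch}, bridges for the consecutive intervals of a chain combine into a bridge for the whole, and their sizes add.

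A bridge for $[s_0,s_m]$ has distinct $\tau$-edges ending at some point $\omega$ and at $\omega g$, so $\omega g\ne\omega$. It therefore suffices to find such a bridge of size $O(n/\kappa)$. Our first lemma extends the linear construction of \cite{BHP}. When $O$ is a point, it gives a bridge of size $k+2$.

\begin{lem}\label{lem:line}
Let $c_0<\dots<c_k$ be a saturated chain, with $k\ge1$ and $c_0$ labelled $t$. Let $O$ be a finite transitive $L_t$-set. Suppose that every $z\in t^\perp$ acting nontrivially on $O$ is dependent on the label of some $c_i$. Then there is an $A$-set of size $(k+2)|O|$ with a chart taking $c_0$ to a copy of $O$, by any prescribed equivariant map, and taking $c_k$ to a thin wall. These walls are distinct and noncrossing, and no interior hyperplane of $[c_0,c_k]$ goes to either.
\end{lem}

\begin{proof}
Take a path with vertices $0,\dots,k+1$ spelling $c_0,\dots,c_k$, and form its product with $O$. For each $z$ as in the statement, let $i(z)$ be the first index at which the label is dependent on $z$. Add the $z$-edges of $O$ at the levels $0,\dots,i(z)$. Consecutive labels are dependent, so none of $c_0,\dots,c_{i(z)}$ is labelled $z$, and Lemma~\ref{lem:comp} applies.

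The edges from level $0$ to level $1$ form a copy of $O$. If $z$ is adjacent to the label of $c_k$, then $i(z)<k$, so the edges from level $k$ to level $k+1$ are thin. Finally, follow the path (II). Moving along $c_i$ does not change the level, because both path edges at level $i+1$ have labels dependent on that of $c_i$. So the path climbs one level at each $c_i$ and nowhere else.
\end{proof}

\subsection{Periodic stretches}
Let $v$ be a cyclically reduced word of length at most $\pi$ whose set of labels $\Lambda$ is connected. The hyperplanes crossed by a geodesic spelling $\cdots vvv\cdots$ form a \emph{periodic family} $\cP$ with \emph{support} $\Lambda$. By connectedness, each letter lies above all copies of $v$ that are at least $d$ places before its own. The geodesics crossing exactly $\cP$ fill out a convex subcomplex $Y(\cP)$, the product of the convex hull of one of them with the complex of $A_{\Lambda^\perp}$. A hyperplane meeting $Y(\cP)$ either belongs to $\cP$ or crosses all its members.

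\begin{lem}\label{lem:fw}
Two periodic families that share a chain of $N$ hyperplanes are equal.
\end{lem}

\begin{proof}
They share the interval spanned by the chain, and this contains at least $2\pi$ full periods of each. So their supports agree. By Fine--Wilf, so do their subsequences on each dependent pair of labels. These subsequences determine the heap. Rearrange both geodesics to contain a path through the interval. By (I) they are then parallel, and so they cross the same hyperplanes.
\end{proof}

A \emph{run} is a maximal segment of the spine that has at least $R$ letters and lies in one periodic family. A spine letter is \emph{free} if it lies in no run. The letters $s_0,s_m$ are free, since $\tau$ occurs only twice. The next lemma builds the junctions at which runs begin and end.

\begin{lem}\label{lem:junction}
Let $\cP$ have support $\Lambda$, and let $o$ be a vertex of $Y(\cP)$. Suppose that one of the following holds.
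\begin{enumerate}
\item[(a)] We have $o\in Y(\cP')$ for a periodic family $\cP'\neq\cP$ with support $\Lambda'\not\subseteq\Lambda^\perp$.
\item[(b)] An edge at $o$ lies in a hyperplane $c$ that misses $Y(\cP)$.
\end{enumerate}
Then there are $e_-,e_+\in\cP$ on opposite sides of $o$, and likewise $f_-,f_+\in\cP'$ in case \textup{(a)}, all within $\pi^{O(1)}$ of $o$, with the following property. Some $A$-set of size $\pi^{O(1)}$ has distinct thin ports for $e_\pm,f_\pm$ (respectively $e_\pm,c$), and the interval between any two of these hyperplanes has a chart taking its ends to their ports and no interior hyperplane to a port.
\end{lem}

\begin{proof}
Translate so that $o=1$. In case (a), choose dependent $x\in\Lambda$ and $y\in\Lambda'$, and put $S=\Lambda^\perp\cup\Lambda'^\perp$. In case (b), let $y$ label $c$. Then $y\notin\Lambda^\perp$, so we may choose $x\in\Lambda$ dependent on $y$, and we put $S=y^\perp$. In both cases $x,y\notin S$. Each family gives two rays from $o$. Mark the $2N$th $x$-hyperplane on each ray of $\cP$, and the $2N$th $y$-hyperplane on each ray of $\cP'$. In case (b), mark $c$ too. We treat $\cP$ below; the argument for $\cP'$ is symmetric.

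\emph{Step 1.} We claim that no $\lambda\in A_S$ takes the $N$th or a later $x$-hyperplane on a ray of $\cP$ to a hyperplane on another ray, or to a different one on the same ray. As $x\notin S$, such a $\lambda$ preserves the number of $x$-hyperplanes between a given one and $o$. So the target is another ray, and $\lambda$ matches the first $N$ of the $x$-hyperplanes on the two rays. By Lemma~\ref{lem:fw}, $\lambda\cP$ is the family of the target ray.

If this family is $\cP'$, then $\Lambda=\Lambda'$. So $\lambda\in A_{\Lambda^\perp}$ preserves $\cP$, contrary to $\cP\ne\cP'$. If it is $\cP$, then $\lambda$ exchanges the first $x$-hyperplanes of the two rays. Then $\lambda^2$ lies in a conjugate of $L_x$ while $\lambda$ does not, which is impossible.

\emph{Step 2.} Stop each ray at its marked hyperplane, and in case (b) include the edge of $c$. Delete from each of these words its largest prefix with labels in $S$, obtaining shortest representatives $h_i$ of cosets in $A_S\backslash A$. Let $\cH$ be the set of elements in whose heap the down-set of every letter is a prefix of some $h_i$. An element is determined by its at most $d$ maximal letters, so $|\cH|=\pi^{O(1)}$.

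Join two elements of $\cH$ when they differ by a final letter. Adding or removing a maximal letter does not affect the down-set of a letter with an adjacent label, so Lemma~\ref{lem:comp} makes $\cH$ an $A$-set. The chart $\phi$ with $\phi(1)=1$ agrees along our paths with the map to $A_S\backslash A$. Two hyperplanes on these paths with labels outside $S$ therefore have the same wall only if they lie in one $A_S$-orbit. In case (b), $A_S$ preserves $c$ and fixes $\phi(1)$, so $\phi(c)$ is thin. By Step 1, each marked hyperplane has a wall shared with no other hyperplane on the paths. These walls do not cross, because $x,y$ are dependent.

\emph{Step 3.} We claim that $\Lambda^\perp$ acts trivially on $\phi(e)$ when $e\in\cP$ is marked. In case (b), no letter in $\cH$ has its label in $\Lambda^\perp$. In case (a), it suffices to show that an element of $\cH$ containing $e$ has all its labels in $\Lambda$.

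If not, take a minimal letter $f$ with label $z\notin\Lambda$. It comes from a ray of $\cP'$. If $z\in\Lambda^\perp$, then $z\in S$, so $f$ has an immediate predecessor. Its label is dependent on $z$ and so is outside $\Lambda$, contrary to minimality. Otherwise $z$ is dependent on the label of a letter between the $N$th and $2N$th $x$-letters of the ray of $e$. Then $f$ lies above that letter, and so above the $N$th $x$-letter. This contradicts Step 1.

\emph{Step 4.} From each marked $e\in\cP$, continue outward along a saturated chain in $\cP$ that meets every label of $\Lambda$ and ends at an $x$-hyperplane. By Step 3, Lemma~\ref{lem:line} applies with $O=\phi(e)$. Attach the resulting $A$-sets by Lemma~\ref{lem:switch}, and take the outer ends of the chains as $e_\pm$ and $f_\pm$. The interval between two marked hyperplanes lies in the union of their two paths, so the required charts exist.
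\end{proof}

\begin{prop}\label{prop:runs}
Suppose that $s_a,s_b$ are free, $b>a+1$, and no spine letter between them is free. Then $[s_a,s_b]$ has a bridge of size $O((b-a)/\kappa)$.
\end{prop}

\begin{proof}
The letters in between are covered by runs $\sigma_1,\dots,\sigma_k$ with distinct families $\cP_i$. Consecutive runs share fewer than $N$ letters. Put $Y_i=Y(\cP_i)$, and let $Y_0$ and $Y_{k+1}$ be the halfspaces behind $s_a$ and beyond $s_b$. The hyperplane $s_b$ is not in $\cP_k$ and does not cross $s_{b-1}$, so $Y_{k+1}$ misses $Y_k$. Likewise $Y_0$ misses $Y_1$.

For $0\le i\le k$, take spine letters $p,q$ that are $3N$ steps before and after the passage from $\sigma_i$ to $\sigma_{i+1}$. If $i=0$ take $p=s_a$, and if $i=k$ take $q=s_b$. By (I) and (III), a path through $[p,q]$ starts in $Y_i$, ends in $Y_{i+1}$, and has length $O(N)$. Project its initial vertex to $Y_{i+1}$.

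If $Y_i$ meets $Y_{i+1}$, the projection lies in both, and we apply Lemma~\ref{lem:junction}(a) there. Its hypothesis on supports holds because consecutive spine labels are dependent. Otherwise, projecting back gives a shortest path between $Y_i$ and $Y_{i+1}$, whose letters lie in $[p,q]$. Choose a saturated chain of them from a minimal letter $c$ to a maximal letter $c'$. Apply Lemma~\ref{lem:junction}(b) to $(\cP_i,c)$ if $i>0$, and to $(\cP_{i+1},c')$ if $i<k$. If $c\ne c'$, bridge $[c,c']$ by Lemma~\ref{lem:line}. In all cases, take the chains in Step 4 long enough that the port behind the junction precedes $p$ and the port beyond it follows $q$.

Now consider one run $\sigma$. Its family has port hyperplanes $f_-<f_+$ from the junction at its start, and $e_-<e_+$ from the junction at its end. Let $\gamma$ be translation by one period, and let $j$ be largest with $\gamma^jf_+<e_-$. Then $|\sigma|/(2\pi)\le j\le|\sigma|$. Put $h=\lfloor\sqrt j/2\rfloor$, $M=\lfloor j/h\rfloor$ and $\delta=\gamma^M$. Since $0\le j-hM<M/4$ and $K$ is large,
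\[
f_+<\delta^{-h}e_-<\delta^{-h}e_+<\delta f_-.
\]
Bridge $[f_+,\delta^{-h}e_-]$ and $[\delta^{-h}e_+,\delta f_-]$ by Lemma~\ref{lem:line}. Match their four ports with the junction ports of $f_+,e_-,e_+,f_-$, in that order. Using translated charts, the chain
\[
f_+<\delta^{-h}e_-<\delta^{-h}e_+<\delta f_-<\delta f_+<\dots<e_-
\]
goes $h$ times around the resulting cycle and then reaches the port of $e_-$. Do this for every run and apply Lemma~\ref{lem:switch}. We get a bridge for $[s_a,s_b]$ in which $\sigma$ costs $O(\pi\sqrt{|\sigma|})+\pi^{O(1)}=O(|\sigma|/\kappa)$ points.
\end{proof}

\subsection{Sharing an action}
Fix $\Lambda\subseteq V$, $r\ge R$ and $\ell=r^K$. A \emph{piece} is a spine segment of $\ell$ letters whose interval has label set $\Lambda$, divided into consecutive \emph{blocks}. A block is \emph{active} if it contains a free letter and its interval has label set $\Lambda$. A free letter $s$ is \emph{good} if its piece has at least $R+d+3$ active blocks within $r$ letters of $s$ on each side.

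For good $s$, choose a letter $q$ with the same label in the interval of the $(R+2)$nd active block after $s$. The \emph{forward name} of $s$ is $[s,q]$, regarded as a labelled heap. Using the next $d+1$ active blocks, choose a saturated chain from $q$ that meets every label of $\Lambda$ and ends at a free letter. This is the \emph{forward tail}, and it has at most $r$ steps by (III). Backward names and tails are defined by reading the word in reverse. Two names \emph{conflict} if one is a prefix of the other.

\begin{lem}\label{lem:names}
A given name conflicts with the forward name of at most one good letter among any $u$ consecutive letters of a piece. The same holds for backward names.
\end{lem}

\begin{proof}
Suppose that it conflicts with the names of $s_a$ and $s_b$, where $0<b-a<u$. The three names begin and end with the same label, and letters with a given label are totally ordered. So the shortest name $J$ is a prefix of the other two.

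Put $e=b+R$. For every label in $\Lambda$, the name $J$ contains a chain of $R+1$ letters with that label. By (III), the copy of $J$ starting at $s_b$ therefore contains $s_e$. So $I'=[s_b,s_e]$ has a copy starting at $s_a$. Write $s_i^*$ for the copy of $s_i$. By (III) again, $s_e^*<s_e$. Thus $I'$ is both a prefix and a suffix of $[s_a,s_e]$, and $wI'=I'w'$ as heaps. Here $w$ has the unique minimal letter $s_a$, so its label set is connected.

For all $k$, the heap $I'$ is a prefix of $w^kI'=I'w'^k$. If this prefix met the last factor, a minimal letter of the intersection would lie above at least $k$ letters of $w^k$. So $I'$ is a prefix of $w^k$ for large $k$.

Some label $z$ occurs at least $R/d$ times among $s_b,\dots,s_e$. Let $s_i$ be one such letter, and let $\nu$ be the number of $z$-letters of $w$. There is a chain of $i-b$ steps from $s_a$ to $s_i^*$, followed by $\nu$ steps to $s_i$. By (III), $\nu\le b-a<u$. Hence $I'$ contains at least $R/(du)-d-1$ full copies of $w$. Since $I'$ has at most $d(R+1)$ letters, we get $|w|\le\pi$. Also $w^2$ is reduced. So $s_b,\dots,s_e$ lie in a periodic family, although $s_b$ is free.
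\end{proof}

In the rest of this subsection we work in $A_\Lambda$, whose actions become $A$-actions through $\rho_\Lambda$. Fix $t\in\Lambda$, and consider names of good letters labelled $t$. By (I), each name has a well-defined first edge. The next lemma sorts the names that arrive at a large wall into small walls of their own.

\begin{lem}\label{lem:sort}
Let $O$ be a $t$-wall of a finite $A_\Lambda$-set, and let $Q'$ be a finite quotient of $A_\Lambda$. Place names at edges of $O$, with no two conflicting at the same edge. Suppose that $Q'$ is faithful on each name, and on the union of any two at the same edge. Then there is an $A_\Lambda$-set $\Sigma$ of size $|O||Q'|^{O(1)}$, containing $O$ as a wall, with the following property. Under the charts taking the first edge of each name to its place, the far ends go to distinct walls other than $O$, each of size $|Q'|^{O(1)}$. No interior hyperplane of a name goes to $O$ or to one of these walls.
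\end{lem}

\begin{proof}
Let $W_x$ be the set of $x$-walls of $Q'$, and put
\[
\Sigma=O\times Q'\times\prod_{x\in\Lambda}\big(\{*\}\sqcup W_x\big).
\]
Write points as $(y,q,(b_x))$. Call $z$ \emph{idle} at a point if $z\in t^\perp$ and $b_x=*$ for every $x\ne z$ dependent on $z$. If $z$ is idle, it acts on $y$ alone. Otherwise it replaces $q$ by $qz$, and applies to $b_z$ the transposition of $*$ with the wall of $(q,qz)$. Idleness of $z$ and this wall are unaffected by generators adjacent to $z$, and idleness is also unaffected by $z$. So we have an action. The $t$-edges starting at the points $(y,1,(*))$ form a copy of $O$.

Read a name placed at $y$. Each letter labelled $z\in t^\perp$ lies above a letter whose label $x\neq z$ is dependent on $z$, and $x\ne t$. Using faithfulness, we see inductively that no letter is idle when read. So $y$ stays fixed, and each $b_x$ with $x\neq t$ records the first $x$-wall crossed and then stays fixed.

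At the far end, every $b_x$ with $x\ne t$ records a wall of $Q'$ that does not cross the final one. Moving by $L_t$ therefore changes no $b_x$, and no generator becomes idle. So the final wall of $\Sigma$ has constant coordinate $y$. The remaining assertions follow by comparing $y$-coordinates for names at different edges, and walls of $Q'$ for names at the same edge.
\end{proof}

Put $U=\lfloor\ell/\kappa\rfloor$. A \emph{window} consists of $2U$ good letters labelled $t$ in one piece. The first $U$ are its \emph{entries} and the last $U$ are its \emph{exits}. An entry and an exit determine an interval, from the end of the backward tail of the entry to the end of the forward tail of the exit.

\begin{prop}\label{prop:share}
Given $D$ windows, one can choose an entry and an exit in each so that the resulting intervals have a common bridge of size $O(D\ell/\kappa)+\ell^{O(1)}$.
\end{prop}

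\begin{proof}
Choose $Q$ by Lemma~\ref{lem:quot} with parameter $d\ell$. Colour its $t$-walls independently and uniformly with $\ell$ colours. Let $\Omega$ consist of $\ell$ copies of $Q$, and let the ports in the $i$th copy be the walls of colour $i$. The ports have $|Q|$ edges in all.

A \emph{strand} of a window is an entry, an exit, and a chart to $\Omega$ taking these two hyperplanes, but no $t$-hyperplane between them, to ports. With probability at least $1/2$, the quotient $Q$ is faithful on the piece. In that case each of the $U^2\ell|Q|$ candidates is a strand with probability at least $\ell^{-2}(1-1/\ell)^\ell\ge1/(4\ell^2)$. So, with probability at least $1/(16\ell^2)$, the quotient is faithful and the window has at least $U^2|Q|/(8\ell)$ strands. If $D$ exceeds a suitable $\ell^{O(1)}$, we can fix $Q$ and the colouring so that this holds for at least $\kappa|Q|$ windows.

A strand places the backward name of its entry and the forward name of its exit at edges of two different ports. Either one of these letters, together with the place of its name, determines the strand. Choose strands for successive windows so that conflicting names never share an edge and no edge receives more than $u$ names. After $j$ choices, the first rule excludes $O(j\ell/u)$ strands by Lemma~\ref{lem:names}, and the second excludes $O(jU/u)$. Since $u=\kappa^3$, we can continue for $c\kappa|Q|$ windows, where $c>0$ is a constant.

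Choose $Q'$ by Lemma~\ref{lem:quot} with parameter $4dr$. As $u\le r$, some choice meets the faithfulness requirements of Lemma~\ref{lem:sort} for at least half of these windows. Keep those windows. Match each port with the wall $O$ of its own copy of $\Sigma$. Match the far wall of each name with the $A$-set that Lemma~\ref{lem:line} gives for its tail. Lemma~\ref{lem:switch} yields a bridge of size $\ell|Q|+\kappa|Q|r^{O(1)}$, which is $O(\ell/\kappa)$ per window because $K$ is large.

Repeat until only $\ell^{O(1)}$ windows remain, and bridge those by Lemma~\ref{lem:line}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:raag}]
Put $\ell_0=R$, $r_j=\kappa R\ell_{j-1}$ and $\ell_j=r_j^K$ for $1\le j\le d$. Choose $\epsilon$ so small that the terms $\ell_j^{O(1)}$ in Proposition~\ref{prop:share} are at most $n/\kappa$. We will cover all but $O(n/\kappa)$ free letters by disjoint intervals with free ends, using bridges of total size $O(n/\kappa)$.

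A segment \emph{of level $j$} has $\ell_j$ spine letters and at most $j$ labels in its interval. Begin by cutting the spine into segments of level $d$, ignoring a remainder of fewer than $\ell_d$ letters. For $j=d,\dots,1$, divide each segment of level $j$ into blocks of $\ell_{j-1}$ letters. If it has fewer than $j$ labels, pass all its blocks to level $j-1$. Otherwise treat it as a piece, with $r=r_j$ and $\ell=\ell_j$.

Divide the piece into stretches of $r$ letters. In each stretch, the free letters of all but the first and last $R+d+3$ active blocks are good. So only $O(\ell/\kappa)$ free letters in active blocks fail to be good.

Now take the labels $t$ in turn. Suppose that an uncovered stretch of the piece contains at least $2U$ good letters labelled $t$ at distance more than $r$ from its ends. Form a window from the first $U$ and the last $U$ of them. Apply Proposition~\ref{prop:share} at once to all windows with the same $j,\Lambda,t$, and declare the resulting intervals covered. In the end the piece has at most $2^d$ windows and $O(U+r)$ uncovered good letters.

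Pass the wholly uncovered blocks with fewer than $j$ labels to level $j-1$. Only $O(1)$ blocks of the piece are partly covered. Every other uncovered free letter lies in an active block and has been counted. No block has zero labels, so the process ends at level $1$. Each level leaves $O(n/\kappa)$ free letters uncovered and uses bridges of total size $O(n/\kappa)$.

It remains to bridge the gaps between consecutive free letters that are not inside a covered interval. If they are adjacent on the spine, use Lemma~\ref{lem:line}. Otherwise use Proposition~\ref{prop:runs}. These bridges also have total size $O(n/\kappa)$. Combining everything gives a bridge for $[s_0,s_m]$ of size $O(n^{1-\epsilon})$.
\end{proof}

\section{Free groups}\label{sec:free}

Let $w\in F_2$ be a reduced word of large length $n$, drawn as a path in the Cayley tree. A finite folded graph extends to an action on its vertex set. So it suffices to find a small folded graph in which $w$ labels a path with distinct ends. Put
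\[
\kappa=\lceil n^{1/5}\rceil,\qquad u=20\kappa^2,\qquad \ell=\kappa u .
\]

\subsection{Random permutations}
The shared actions will now be random. The following lemma uses the switching method for random graphs \cite{McK}.

\begin{lem}\label{lem:random}
Let $M=\lceil C\ell\log\ell\rceil$, with $C$ a large constant, and let the generators act as independent uniform permutations of $M$ points. Let $v$ be a nonempty reduced word of length at most $\ell$. With probability at least $1/2$, the path reading $v$ from a uniformly random point uses its first edge and its last edge only once each.
\end{lem}

\begin{proof}
A step of a subpath is \emph{single} if that subpath uses its edge only once. The subpath is \emph{sparse} if at least half of its steps are single.

Fix a nonempty subword and a step $i$ of it. Suppose that its subpath is closed and step $i$ is single. Exchange the terminal vertex of that edge with that of any of the at least $M-\ell$ unused edges with the same label. The parts before and after step $i$ are unchanged. Reading them forward and backward from the base point recovers both ends of the old edge, and hence recovers the old permutations and the exchange. So this event has probability at most $1/(M-\ell)$. Summing over $i$, the subpath is closed and sparse with probability at most $2/(M-\ell)$.

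Suppose that some subpath is not sparse, and take a shortest one, of length $m$. It has more than $m/4$ pairs of steps on a common edge. Since $v$ is reduced, each pair bounds a nonempty closed proper subpath, which is sparse by minimality. Each such subpath arises from at most two pairs, so there are more than $m/8$ of them.

For each $k$, cover $v$ by $O(\ell/2^k)$ stretches of length at most $2^{k+2}$, so that every subword of length less than $2^{k+1}$ lies in one. A stretch contains $O(4^k/M)$ closed sparse subpaths on average. By Markov's inequality, it contains $2^k/8$ of them with probability $O(2^k/M)$. So all subpaths are sparse, except with probability $O(\ell\log\ell/M)$.

If all subpaths are sparse and the first edge is reused, then a closed sparse subpath starts at time $0$ or $1$. This has probability $O(\ell/M)$. The last edge is treated in the same way.
\end{proof}

\subsection{Runs}
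In this section, a \emph{run} is a maximal subpath of $w$ with at least $u$ edges whose label has period at most $u/10$. It is \emph{long} if it has at least $100u$ edges. A run lies on a periodically labelled line, its \emph{axis}, which meets $w$ exactly in the run. By Fine--Wilf, distinct axes share fewer than $u/5$ edges.

\begin{lem}\label{lem:wrap}
Let $J$ be a subpath of $w$ with at least $10u$ edges. Let $T_J$ be the union of $J$ with the axes of the long runs contained in $J$. Then $T_J$ maps, preserving labels, onto a folded graph $B_J$ in which each of these axes has $O(u\log n)$ vertices. The balls of radius $3u$ about the ends of $J$ map isomorphically onto disjoint balls of $B_J$.
\end{lem}

\begin{proof}
Consider a long run of length $L$ and period $p\le u/10$. At most $41u/p$ integers $j$ satisfy $|jp-L|<20u$, and they lie in $[1,2n]$. Put $B=C'(u/p)\log n$. Each such $j$ has at most $\log(2n)/\log B$ prime factors in $[B,2B]$. So, if $C'$ is large, some prime $q\in[B,2B]$ divides none of them. Then $L$ is at distance at least $20u$ from every multiple of $pq$.

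Two axes that meet have a common point on $w$, since we are in a tree. So all branch points of $T_J$ on our axis lie within $u$ of the ends of the run. Wrap the axis around a cycle of length $pq=O(u\log n)$. The neighbourhoods of radius $u$ of the two ends embed in this cycle at distance at least $18u$ from each other, so the graph stays folded. Doing this for each axis gives $B_J$.
\end{proof}

Call a vertex $\beta$ at distance at least $u$ from the ends of $w$ \emph{aperiodic} if the $u/2$ edges centred at $\beta$ do not lie in a run. Away from the ends of $w$, the endpoints of runs and the vertices in no run are aperiodic.

The \emph{exits} of $\beta$ are $u/2$ consecutive edges starting between $u/4$ and $3u/4$ steps before $\beta$. The $u$ edges beginning with an exit do not lie in a run. A \emph{ray} of an exit $e$ is a reduced path of length $3u$ that starts with $e$ and lies in the union of $w$ with the axes of the long runs beginning after $e$. There are at most two rays. One follows $w$, and the other turns backward along an axis. The \emph{entries} of $\beta$ and their rays are defined in the same way after reversing $w$.

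\begin{lem}\label{lem:rays}
A given word labels a ray of at most $10$ exits of $\beta$, and likewise for entries.
\end{lem}

\begin{proof}
It suffices to show that two exits at distance $\delta\le u/10$ cannot have equally labelled rays of the same kind. If they did, both rays would follow the same route, and the earlier ray would have period $\delta$. If it follows $w$ for $u$ edges, these edges lie in a run, which is impossible. Otherwise it has at least $2u$ edges on an axis, and by Fine--Wilf it lies wholly on that axis. But the exit is not on the axis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Cut $w$ into \emph{cells} of $u$ edges, and group these into at most $\kappa^2$ blocks of at most $\kappa$ cells. A cell is \emph{rough} if it contains an aperiodic vertex. A block is \emph{heavy} if it has at least $50$ rough cells. In each heavy block, take the entries of an aperiodic vertex in its $20$th rough cell, and the exits of one in its $20$th rough cell from the end.

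Choose an action as in Lemma~\ref{lem:random}. Independently, choose two of its $4M$ oriented edges uniformly at random, the \emph{in-port} and the \emph{out-port}. A \emph{strand} of a heavy block is a path that reads $w$ from an entry to an exit, begins with the in-port, ends with the out-port, and uses neither edge otherwise. Let $Z$ be the number of strands of the block. By Lemma~\ref{lem:random},
\[
\mathbb EZ\ge\Big(\frac u2\Big)^2\cdot\frac M2\cdot\frac1{(4M)^2}=\frac{u^2}{128M}.
\]
A strand is determined by its entry, and also by its exit, so $Z\le u/2$. Hence, with probability at least $u/(128M)\ge c/(\kappa\log n)$, we have $Z\ge u^2/(256M)\ge c\kappa/\log n$.

Suppose that $D\le\kappa^2$ heavy blocks have not yet been given strands. For some choice of action and ports, at least $cD/(\kappa\log n)$ of them have at least $c\kappa/\log n$ strands. Choose strands for these blocks one at a time, so that no two chosen exits, and no two chosen entries, have equally labelled rays. By Lemma~\ref{lem:rays}, each choice excludes at most $40$ strands of any other block. So this action serves at least a fraction $c'/(\kappa\log n)$ of the remaining blocks. After $O(\kappa\log^2n)$ rounds every heavy block has a strand, and the actions used have $O(\kappa^4\log^3n)$ points in all.

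Remove from $w$ the part strictly between the chosen entry and exit of each heavy block. The remaining subpaths $J$ have at least $10u$ edges each, and together they meet $O(\kappa^2)$ rough cells. A long run that meets $J$ without lying in it has at most $u$ edges in $J$, because it contains an entry or exit at an end of $J$. An edge in no long run is within $O(u)$ of a rough cell or an end of $w$, as are the endpoints of every long run. So the graphs $B_J$ have $O(\kappa^2u\log n)=O(\kappa^4\log n)$ vertices in all.

Delete the two ports from each action. When $J$ begins with an exit, attach its initial vertex, which is a leaf of $B_J$, to the initial vertex of the corresponding out-port. When $J$ ends with an entry, attach its final vertex to the terminal vertex of the corresponding in-port. Among the graphs attached at one port, identify equally labelled paths leading away from the port.

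By the choice of strands, these identifications stop at depth less than $3u$. They thus take place inside the disjoint trees given by Lemma~\ref{lem:wrap}, and the resulting graph is folded. The word $w$ labels a path in it that alternates between the graphs $B_J$ and the strands. The two ends of this path are distinct vertices of the graphs $B_J$ and take part in no identification. Hence $D_{F_2}(w)=O(\kappa^4\log^3n)=O(n^{4/5}\log^3n)$.
\end{proof}

\end{document}
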